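# The Curie–Weiss law for the critical Ising model on the torus in dimensions d > 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law of the magnetisation of the nearest-neighbour Ising model on the torus, throughout the critical window, in every dimension $d>4$. It is the quartic law of the Curie–Weiss model. This proves a conjecture of Camia, Jiang and Newman, and the case $d>4$ of a conjecture of Liu, Panis and Slade. We also prove that Landau's equation of state is asymptotically exact on $\mathbb Z^d$. The proofs use random currents and need no small parameter.

## 1. Introduction

Fix $d>4$. Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, identified with $[-L/2,L/2)^d\cap\mathbb Z^d$. Put $V=L^d$ and $M=\sum_{x\in\mathbb T}\sigma_x$. The Ising measure has weights $\exp(\beta\sum_{xy}\sigma_x\sigma_y+hM)$, where the sum is over edges. Write
$$\tau(x,y)=\langle\sigma_x\sigma_y\rangle_{\beta,h},\qquad m=m_L(\beta,h)=\langle\sigma_0\rangle_{\beta,h},\qquad \chi=\chi_L(\beta)=V^{-1}\langle M^2\rangle_{\beta,0}.$$
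Thus $\tau$ is not truncated, and $\chi$ is always taken at zero field.

On $\mathbb Z^d$, let $\beta_c$ be the critical point, $m_\infty$ the magnetisation, $\chi_\infty$ the susceptibility, and $G_\beta$ the zero-field two-point function. Put $G=G_{\beta_c}$ and $|x|=\max(1,\|x\|_\infty)$.

### Previous results

On the complete graph at criticality, $M/V^{3/4}$ has a limit density proportional to $e^{-x^4/12}$ [SG]. Brézin and Zinn-Justin [BZ] predicted the same law, up to scale, on tori of dimension $d>4$. This problem motivated Camia, Jiang and Newman, who conjectured that the rescaled magnetisation and Lee–Yang zeros converge at $\beta_c$ [CJN, Conjecture 1].

The best result for the Ising model is due to Liu, Panis and Slade [LPS], building on [Pap] and [DP]. At $\beta=\beta_c-c_4V^{-1/2}$, with $c_4$ a large constant, they proved that $\chi\asymp V^{1/2}$, that $\tau(0,x)\asymp|x|^{2-d}+V^{-1/2}$, and that the normalised fourth cumulant stays away from zero. At $\beta_c$ itself they obtained only the lower bounds on $\chi$ and $\tau$. The limit law is their Conjecture 1.5.

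For weakly coupled $|\varphi|^4$ models, renormalisation gives the limit law throughout the window on the hierarchical lattice [MPS], and at the critical point on the torus [Park].

For the Ising model on $\mathbb Z^d$, the mean-field power laws for susceptibility and magnetisation are known up to constant factors [A, ABF, AF]. Panis [Pan] proved that $(\beta_c-\beta)\chi_\infty(\beta)$ converges.

### New results

**Theorem 1.** Let $d>4$. There are constants $A,g\in(0,\infty)$ with the following property. Let $\nu_s$ be the probability measure
$$\nu_s(dx)\propto\exp\Big(\frac{sx^2}{2A}-\frac{gx^4}{24}\Big)dx,\qquad\text{and put}\quad f(s)=\int x^2\,d\nu_s .$$
Suppose $h=0$ and $V^{1/2}(\beta_L-\beta_c)\to s\in\mathbb R$ as $L\to\infty$. Then at $\beta=\beta_L$:

**(a)** $\langle e^{zM/V^{3/4}}\rangle\to\int e^{zx}d\nu_s$ locally uniformly in $z\in\mathbb C$. In particular $M/V^{3/4}$ converges to $\nu_s$ in law and with all moments, and $\chi\sim f(s)V^{1/2}$.

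**(b)** If $x_L\in\mathbb T$ and $|x_L|\to\infty$, then $\tau(0,x_L)=G(x_L)+(f(s)+o(1))V^{-1/2}$.

**(c)** For each $j$, the $j$-th zero of $z\mapsto\langle e^{zM}\rangle$ on the positive imaginary axis, multiplied by $V^{3/4}$, converges to the $j$-th such zero of $\int e^{zx}d\nu_s$.

For example, at $\beta_c$ the Binder ratio $\langle M^4\rangle/\langle M^2\rangle^2$ tends to $\Gamma(1/4)^4/(8\pi^2)=2.188\ldots$. Theorem 1 proves [CJN, Conjecture 1]. It also proves [LPS, Conjecture 1.5] for $d>4$, with the plateau formula understood as $|x|\to\infty$ (it cannot hold at $x=0$).

The same two constants govern the infinite system, on both sides of $\beta_c$.

**Theorem 2.** Let $d>4$, $s\in\mathbb R$ and $\eta>0$. As $\varepsilon\downarrow0$, the quantity $\varepsilon^{-1}m_\infty(\beta_c+s\varepsilon^2,\eta\varepsilon^3)$ converges to the unique positive solution $x$ of
$$\eta=\frac g6x^3-\frac sAx.$$
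In particular $m_\infty(\beta_c,h)\sim(6h/g)^{1/3}$ as $h\downarrow0$.

We do not treat $d=4$, and we obtain no rates of convergence.

### Outline

The main step, Proposition 7, says that the energy density and $(M/V)^2$ respond proportionally to a magnetic field. Changing $\beta$ inside the window is therefore asymptotically the same as adding a Curie–Weiss interaction. Its proof combines a reflection estimate for large distances (Section 4) with a Liouville-type lemma for bounded distances (Section 5).

A sixth-order bound (Section 3) and the Gaussian transform used in [CJN] then identify the law from the far subcritical side of the window. The upper bound on $\chi$ comes last, by a continuity argument.

## 2. Preliminaries

Throughout, $\beta\in[\beta_c/2,2\beta_c]$ and $h\in[0,1]$. The constant $K$ may change from line to line. Let $B_r=[-r,r]^d\cap\mathbb Z^d$, with inner boundary $\partial B_r$.

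### 2.1 Quoted results

We use the Griffiths, GHS, Lebowitz and FKG inequalities, the Lee–Yang theorem, and the following facts.

**(I1)** $G(x)\asymp|x|^{2-d}$ [DP], $G$ is nonincreasing in the modulus of each coordinate [MMS], and $\chi_\infty(\beta)\asymp(\beta_c-\beta)^{-1}$ [A].

**(I2)** The Gibbs measure at $(\beta_c,0)$ is unique [AF, ADS]. For $h>0$ we have $m_L\to m_\infty$.

**(I3)** At $h=0$, the infrared bound $\hat\tau(k)\le(2\beta\sum_i(1-\cos k_i))^{-1}$ holds for $k\ne0$ [FSS]. By Parseval's identity, $\sum_x\tau(0,x)^2\le K+\chi^2/V$.

The usual reflection proof of (I3) also covers odd $L$. Each reflection then has one plane through edges and one through sites, and one conditions on the spins in the latter before applying Cauchy–Schwarz.

**(I4)** Let $h=0$, $\beta<\beta_c$ and $\Gamma(x)=\sum_uG_\beta(x+Lu)$. By [LPS, Propositions 1.7, 1.8 and Corollary 2.2], on $\mathbb T$ we have
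$$\Gamma\le G_\beta+K\chi_\infty/V,\qquad 0\le\Gamma-\tau(0,\cdot)\le K(\chi_\infty/V)\,\Gamma*\Gamma^2*\Gamma .$$
Consequently
$$\tau(0,x)\le G_\beta(x)+K\chi_\infty/V,\qquad 0\le\chi_\infty-\chi\le K\chi_\infty^3/V. \tag{1}$$
The last bound follows by summation if $\chi_\infty^2\le V$, and is trivial otherwise.

**(I5)** There are $c_4,c_5>0$ such that the following hold at $h=0$ and $\beta=\beta_c-\lambda V^{-1/2}$ [LPS, Theorems 1.1 and 1.4]. For fixed $\lambda\ge c_4$ and large $L$, we have $\tau(0,x)\ge G_\beta(x)$ when $|x|\ge c_5$. For $\lambda=c_4$, we have $\limsup_L\langle M^4\rangle/\langle M^2\rangle^2<3$.

### 2.2 Random currents

Represent the field by a ghost vertex $\star$, with $\sigma_\star=1$, joined to every site with coupling $h$. Call this full model $J$. A *submodel* $H$ is obtained by lowering lattice couplings and deleting vertices. We write $H\setminus S$ for the result of deleting $S$ from $H$.

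Set $\tau_H(x,y)=\langle\sigma_x\sigma_y\rangle_H$, with deleted spins interpreted as $0$. Then $\tau_H\le\tau$ and $\tau(x,\star)=m$. A superscript $\circ$ denotes the value at $h=0$.

A current $n$ assigns a nonnegative integer to each edge, and an edge is *open* if this integer is positive. The sources $\partial n$ are the vertices of odd degree. The weight is $w_H(n)=\prod_eH_e^{n_e}/n_e!$, where $H_e$ is the coupling of $e$. Put $Z_H=\sum_{\partial n=\emptyset}w_H(n)$ and
$$\mathbf E^{X,Y}_{H,H'}[F]=\frac1{Z_HZ_{H'}}\sum_{\partial n_1=X,\ \partial n_2=Y}w_H(n_1)w_{H'}(n_2)F .$$
This measure has total mass $\langle\sigma_X\rangle_H\langle\sigma_Y\rangle_{H'}$. We write $\mathbf E_H$ if $H'=H$, and $xy$ for $\{x\}\triangle\{y\}$. Connections and clusters $\mathcal C(\cdot)$ refer to $n_1+n_2$, and may use the ghost.

We use the following form of the *switching lemma* [A; ADS, Lemma 2.2]. Let $H'=H\setminus S$, and let $F(n_1+n_2)$ vanish unless $x$ and $y$ are connected within $H'$. Then
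$$\mathbf E_{H,H'}^{X,Y}[F]=\mathbf E_{H,H'}^{X\triangle xy,\,Y\triangle xy}[F].$$

Define a measure on vertex sets $C$, of total mass $\tau_H(x,y)$, by
$$\mu_H^{xy}(C)=\mathbf E_H^{xy,\emptyset}[\mathcal C(x)=C]=W_H^{xy}(C)\,(Z_{H\setminus C}/Z_H)^2 . \tag{2}$$
Here $W_H^{xy}(C)$ is the total weight of pairs of currents on $C$, with sources $xy$ and $\emptyset$, whose sum connects $C$. It is zero unless $x,y\in C$, and it depends only on couplings inside $C$.

Switching $vy$ and conditioning on $\mathcal C(S)$ gives
$$\mu_H^{xy}(v\in C,\ C\cap S=\emptyset)=\mathbf E_H^{\emptyset,\emptyset}\big[\tau_{H\setminus\mathcal C(S)}(x,v)\,\tau_{H\setminus\mathcal C(S)}(v,y)\big]. \tag{3}$$
This yields two standard facts (compare [AD, Appendix A]):
$$\mu_H^{xy}(v\in C)=\tau_H(x,v)\tau_H(v,y), \tag{4}$$
$$\mu_H^{xy}(v,w\in C)\le\tau_H(v,w)\big[\tau_H(x,v)\tau_H(w,y)+\tau_H(x,w)\tau_H(v,y)\big]. \tag{5}$$
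For (5), subtract (3) with $S=\{w\}$ from (4), and use $ab-a'b'\le a(b-b')+b(a-a')$ for $a'\le a$ and $b'\le b$.

If $n_1$ has sources $xy\subset B_r$ but does not connect them within $B_r$, then $\mathcal C(x)$ meets $\partial B_r\cup\{\star\}$. Hence (4) gives
$$\mathbf E_H^{xy,\emptyset}[n_1\text{ does not connect }x,y\text{ within }B_r]\le e_r(x,y):=m^2+\sum_{z\in\partial B_r}\tau(x,z)\tau(z,y). \tag{6}$$

**Lemma 3.** Let $H'$ be a submodel of $H$. Let $S\subset\mathbb T$ contain every newly deleted vertex and an endpoint of every altered edge. Then for $0\le F\le1$,
$$|\mu_H^{xy}(F)-\mu_{H'}^{xy}(F)|\le\sum_{w\in S}\tau_H(x,w)\tau_H(w,y).$$

*Proof.* By Griffiths' inequalities, $Z_{H\setminus C}/Z_H$ is nonincreasing in each coupling. So (2) gives $\mu_H^{xy}(C)\le\mu_{H'}^{xy}(C)$ when $C\cap S=\emptyset$. By (4), the positive part of $\mu_H^{xy}-\mu_{H'}^{xy}$ has mass at most the stated bound. The negative part has no larger mass, because $\tau_H\ge\tau_{H'}$. ∎

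### 2.3 Response to the field

Put $\rho_H^x(C)=\sum_{a\in\mathbb T}\mu_H^{xa}(C)\mathbf 1[\star\notin C]$. By (4), its total mass is $\partial_h\langle\sigma_x\rangle_H$. By (2),
$$\partial_h\rho_H^x(C)=-2\Delta_H(C)\rho_H^x(C),\qquad\Delta_H(C):=\langle M\rangle_H-\langle M\rangle_{H\setminus C}\ge0. \tag{7}$$
So $\rho\le\rho^\circ$, the function $\langle\sigma_x\rangle_H$ is concave in $h$, and $m\le h\chi$. By (4) and (5) at zero field,
$$\rho_H^x(1)\le\chi,\qquad\rho_H^x(w\in C)\le\chi\tau(x,w),\qquad\rho_H^x(|C|)\le\chi^2,\qquad\rho_H^x(|C|^2)\le2\chi^3. \tag{8}$$

Our two basic quantities, both in $[0,1]$, are
$$q_H(y)=\frac{\langle\sigma_y\rangle_H}{m},\qquad p_H(x,y)=\frac1\chi\sum_C\rho_H^x(C)\,q_{H\setminus C}(y).$$
At $h=0$ they are defined by continuity, so $q^\circ_H(y)=\chi^{-1}\sum_a\tau^\circ_H(y,a)$.

By (2), $\mu_H^{xa}(C)\mu_{H\setminus C}^{yb}(D)=\mu_H^{yb}(D)\mu_{H\setminus D}^{xa}(C)$. Hence $p_H^\circ$ is symmetric, and for $h>0$,
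$$p_H(x,y)=\frac1m\sum_D\mu_H^{y\star}(D)\,q^\circ_{H\setminus D}(x). \tag{9}$$

Switching shows that the covariance of $\sigma_x\sigma_y$ and $\sigma_a$ equals $\mathbf E_H^{xy\triangle a\star,\emptyset}[x\not\leftrightarrow y]$. On this event $\mathcal C(x)$ contains exactly one of $a$ and $\star$. Conditioning on $\mathcal C(x)$ and summing over $a$ gives
$$\partial_h\tau_H(x,y)=m\chi\,\big(p_H(x,y)+p_H(y,x)\big). \tag{10}$$
For the full model write $p=p_J$ and $\bar p=V^{-1}\sum_xp(0,x)$. By the symmetries of the torus, $p$ is symmetric.

In the setting of Lemma 3,
$$0\le q_H(y)-q_{H'}(y)\le\sum_{w\in S}\tau(y,w),\qquad |p^\circ_H(x,y)-p^\circ_{H'}(x,y)|\le\sum_{w\in S}\big(\tau(x,w)+\tau(y,w)\big). \tag{11}$$
The first bound also holds for $q^\circ$.

Finally, let $H^{C,t}$ be obtained by multiplying each lattice coupling by $t$ once for each of its endpoints in $C$. At $t=0$ the sites of $C$ are isolated. Differentiating $\langle M\rangle$ in $t$ and using (10) gives
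$$\Delta_H(C)=|C|\tanh h+m\chi\sum_{u\in C}\sum_{v\sim u}H_{uv}\int_0^1t^{\mathbf 1[v\in C]}\big(p_{H^{C,t}}(u,v)+p_{H^{C,t}}(v,u)\big)dt\le K|C|m\chi. \tag{12}$$
The last step uses $m\ge\tanh h$ and $\chi\ge1$.

## 3. A sixth-order bound

Define a probability measure $\pi$ and a bounded function $k$ on sets $C\ni0$ by
$$\pi(C)=\chi^{-2}\sum_x\rho_J^{x\circ}(C),\qquad k(C)=\chi^{-2}+2\beta\sum_{v\sim0}\int_0^1t^{\mathbf 1[v\in C]}\,p^\circ_{J^{C,t}}(0,v)\,dt .$$
Put $g_L(\beta)=2\pi(k)$.

**Proposition 4.** Uniformly in $L$, $\beta$ and $h$,
$$m=\chi h-\tfrac16g_L\chi^4h^3+O(\chi^7h^5).$$

*Proof.* Put $\epsilon=h^2\chi^3$. By (7) and (12), in every submodel
$$0\le\rho^\circ(C)-\rho(C)\le K|C|h^2\chi^2\rho^\circ(C).$$
By (8), it follows that $(\rho^\circ-\rho)(1)\le K\chi\epsilon$ and $(\rho^\circ-\rho)(|C|)\le K\chi^2\epsilon$.

Integrating the first bound in $h$ gives $\langle\sigma_v\rangle_H=h\chi(q_H^\circ(v)+O(\epsilon))$. Using that bound again,
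$$m\chi\,p_H(u,v)=\sum_C\rho_H^u(C)\langle\sigma_v\rangle_{H\setminus C}=h\chi^2\big(p_H^\circ(u,v)+O(\epsilon)\big).$$
So (12) becomes $\Delta_J(C)=h\chi^2\sum_{u\in C}(k(C-u)+O(\epsilon))$. Now (7), the second bound and translation invariance give
$$\partial_h^2m=-2\sum_C\rho_J^0(C)\Delta_J(C)=-2h\chi^4\big(\pi(k)+O(\epsilon)\big).$$
Integrate twice. ∎

## 4. A reflection estimate

We will use the hypothesis
$$\tau(0,x)\le K_0\big(|x|^{2-d}+V^{-1/2}\big)\quad\text{for all }x\in\mathbb T. \tag{P}$$
Constants may depend on $K_0$. Put $\delta(x)=|x|^{4-d}+L^{2-d/2}$.

**Proposition 5.** Under (P), $|p(0,x)-\bar p|\le K\delta(x)$. If also $h=0$, then $|\partial_\beta(\tau(0,x)-\chi/V)|\le K\delta(x)$.

*Proof.* We use folded currents, as in [ADTW, DP]. Let $x,x'$ differ only in coordinate $i$, with $0\le x_i<x_i'\le L/2$. Let $\theta$ be the reflection exchanging them. Its two fixed planes cut the torus into open halves $\mathbb T_\pm$, with $0,x\in\mathbb T_+$.

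Subdivide each edge bisected by a fixed plane, giving its two halves the coupling $\beta'$ with $\cosh2\beta'=e^{2\beta}$. Each subdivision preserves correlations and multiplies $Z$ by $e^\beta$. Let $\Pi$ consist of all fixed vertices, including the midpoints and the ghost. For $y\in\mathbb T_+$ put
$$T(y)=\tau(x,y)-\tau(x',y).$$

*Step 1: a cluster formula for $T$.* Fold a current $n$ into the pair $n_1=n$, $n_2=n\circ\theta$ on the edges touching $\mathbb T_+$. Suppose $n_1+n_2$ connects $x$ to $\Pi$. Switching along such a path changes $\partial n$ by $\{x,x'\}$, since the two changes at the endpoint in $\Pi$ cancel. These configurations therefore cancel in $T(y)$.

Every current with sources $x'y$ is of this kind. Hence
$$T(y)=\sum_{C\subset\mathbb T_+}\vartheta_y(C),\qquad\vartheta_y(C)=W_J^{xy}(C)\,e^{-\beta b(C)}\,\frac{Z_{J\setminus(C\cup\theta C)}}{Z_J},$$
where $b(C)\le2|C|$ counts the bisected edges touching $C$.

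By (12), $0\le-\partial_h\log\vartheta_y(C)\le K|C|m\chi$.

At $h=0$ we also have $|\partial_\beta\log\vartheta_y(C)|\le K|C|$. Indeed, $\beta\partial_\beta\log W$ is the mean total current inside $C$. Given its parity and whether it vanishes, the current on an edge has bounded mean. For the ratio of partition functions, put $S=C\cup\theta C$. Lemma 3 and (P) give
$$\sum_{uv}\big(\tau(u,v)-\tau_{J\setminus S}(u,v)\big)\le K|S|\sum_w\tau(0,w)^2\le K|S| .$$
Using (10), we conclude that
$$|p(0,x)-p(0,x')|\le K\vartheta_0(|C|),\qquad\text{and at }h=0,\quad|\partial_\beta T(0)|\le K\vartheta_0(|C|). \tag{13}$$

*Step 2: the size of $C$.* Let $U\subset\mathbb T_+$ be the set of sites not connected to $\Pi$ by $n_1+n_2$. Given $U$, the two currents inside $U$ are constrained only by their sources. Write $\tau_U,\mu_U$ for the zero-field model on $U$. There are thus weights $a(U)\ge0$, independent of $y$, with $\vartheta_y=\sum_Ua(U)\mu_U^{xy}$. By (4),
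$$\vartheta_0(w\in C)=\sum_Ua(U)\tau_U(x,w)\tau_U(w,0)\le T(w)\tau(w,0).$$

By Step 1, $T$ decreases in $h$, so $\sum_wT(w)\le\sum_w\tau^\circ(x,w)(\mathbf 1_{\mathbb T_+}-\mathbf 1_{\mathbb T_-})(w)$. The last factor has mean zero, depends only on $w_i$, and has normalised Fourier coefficients bounded by $1$. By (I3),
$$\sum_wT(w)\le\sum_{j=1}^{L-1}\hat\tau^\circ(2\pi je_i/L)\le KL^2 .$$
Together with (P) and $T(w)\le\tau(x,w)$, this gives
$$\vartheta_0(|C|)\le K\sum_w\tau(x,w)|w|^{2-d}+KV^{-1/2}L^2\le K\delta(x).$$

*Step 3: averaging.* By symmetry we may take all coordinates of $x$ in $[0,L/2]$. Move them one at a time to $\lfloor L/2\rfloor$, applying (13) each time. This compares each of the two quantities at $x$ with its value at a fixed corner, with error $K\delta(x)$. The average of $\delta$ over $\mathbb T$ is $O(L^{2-d/2})$, so the proposition follows. ∎

## 5. A Liouville lemma

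Call a sequence of parameters *critical* if $L\to\infty$, $\beta\to\beta_c$ and $h\to0$. A *local dilution* is a function $t$ from the edges of $\mathbb Z^d$ to $[0,1]$ that equals $1$ outside a finite set. Let $H^t$ have lattice couplings $t_eH_e$.

Take a critical sequence, and let $H=J\setminus C$ with $C\subset\mathbb T$ and $\operatorname{dist}(0,C)\to\infty$. By (I2), the spin measure of $H$ converges locally to the critical state. Consequently
$$Z_{H^t}/Z_H\to\zeta_t>0,\qquad\tau_{H^t}(y,v)\to G^t(y,v)\le G(v-y),$$
with limits independent of the sequence.

The probability that a sourceless current vanishes on a finite edge set is such a ratio $Z_{H^t}/Z_H$. By inclusion–exclusion, its set of open edges therefore has a local limit law independent of the sequence. Also,
$$\limsup e_r(y,v)\le Kr^{3-d}\qquad\text{for }y,v\in B_{r/2}. \tag{14}$$

**Lemma 6.** For every local dilution $t$ and $y\in\mathbb Z^d$ there is $\psi_t(y)\in[0,1]$, with $\psi_1\equiv1$, such that the following holds. Along every critical sequence and for every $R\to\infty$,
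$$\sup_{C\subset\mathbb T\setminus B_R}\big|q_{J^t\setminus C}(y)-\psi_t(y)\,q_{J\setminus C}(0)\big|\to0 .$$
In particular this holds for $q^\circ$.

*Proof.* We adapt the multiscale second-moment idea from the mixing argument of [AD]. By continuity we may assume $h>0$. Fix any sequence of sets $C$ and put $H=J\setminus C$.

*Step 1: a kernel.* For each $\epsilon>0$ there is a finitely supported $\varphi:\mathbb Z^d\to[0,\epsilon]$ such that, for every unit vector $e$,
$$\sum_v\varphi(v)G(v)=1,\qquad2\sum_{v,v'}\varphi(v)\varphi(v')G(v)G(v-v')\le1+\epsilon^2,\qquad\|(\varphi G)(\cdot+e)-\varphi G\|_1\le\epsilon. \tag{15}$$

To construct it, put $\Sigma_r=\sum_{B_r}G\asymp r^2$ and $\varphi=N^{-1}\sum_{j=1}^N\mathbf 1_{B_{r_j}}/\Sigma_{r_j}$, where $1\ll r_1\ll\dots\ll r_N$. The double sum in (15) is the average over $(i,j)$ of
$$I_{ij}=\frac1{\Sigma_{r_i}\Sigma_{r_j}}\sum_{v\in B_{r_i},\,v'\in B_{r_j}}G(v)G(v-v').$$
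We have $I_{ij}\le\Sigma_{r_i+r_j}/\Sigma_{r_j}$. This is bounded when $i=j$, and arbitrarily close to $1$ when $i<j$. When $i>j$, we have $I_{ij}\le|B_{r_j}|\,\|G\|_2^2/\Sigma_{r_i}$, which is arbitrarily small. So the second condition holds for large $N$.

For the third condition, the monotonicity in (I1) makes the sum along each line telescope. The total variation of $G\mathbf 1_{B_r}$ in direction $e$ is therefore $2\sum_{v\in B_r,\,v\cdot e=0}G(v)\le Kr=o(\Sigma_r)$.

*Step 2: concentration.* Consider the probability measure $\mathbb E_H=m^{-1}\mathbf E_{J,H}^{y\star,\emptyset}$ and the variable
$$\mathcal N=\sum_v\varphi(v-y)\mathbf 1[y\leftrightarrow v\text{ within }H].$$
We claim that $\limsup\mathbb E_H|\mathcal N-1|\le\epsilon$.

If $H=J$, this follows from (4), (5) and (15), because $\tau(v,\star)=m$ for every $v$.

For general $H$, let $\mathcal N_r$ count only connections within $B_r$. Switching $yv$ and using (6) gives $\mathbb E_H(\mathcal N-\mathcal N_r)\le\sum_v\varphi(v-y)e_r(y,v)$. The same holds for $J$. For fixed $r$, the laws of $\mathcal N_r$ under $\mathbb E_H$ and $\mathbb E_J$ differ by $o(1)$, because $n_1$ has the same law in both and the open edges of $n_2$ have the same local limit. The claim follows from (14) on letting $r\to\infty$.

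*Step 3: a mean-value property.* Put
$$Y=\mathbf 1[y\leftrightarrow\star\text{ within }H]\prod_et_e^{(n_1+n_2)_e}\in[0,1],\qquad\kappa=\frac{Z_{J^t}Z_{H^t}}{Z_JZ_H}\to\zeta_t^2 .$$
Switching $y\star$ gives $\mathbb E_H[Y]=\kappa\,q_{H^t}(y)$. Switching $v\star$ instead gives
$$\mathbb E_H\big[Y\,\mathbf 1[y\leftrightarrow v\text{ within }H]\big]=\frac1m\mathbf E_{J,H}^{yv,v\star}\Big[\mathbf 1[y\leftrightarrow v\text{ within }H]\prod_et_e^{(n_1+n_2)_e}\Big].$$
By (6) and (14), removing the indicator on the right costs $o(1)$. Without it, the right side equals $\kappa\,\tau_{J^t}(y,v)q_{H^t}(v)$. Comparing $\mathbb E_H[Y]$ with $\mathbb E_H[Y\mathcal N]$, we obtain
$$\limsup\Big|q_{H^t}(y)-\sum_v\varphi(v-y)G^t(y,v)\,q_{H^t}(v)\Big|\le\zeta_t^{-2}\epsilon. \tag{16}$$

*Step 4: conclusion.* Apply (16) with $t\equiv1$ at neighbouring sites $y,y'$. By (15), $\limsup|q_H(y)-q_H(y')|\le3\epsilon$. Since $\epsilon$ is arbitrary, $q_H(v)-q_H(0)\to0$ for every fixed $v$.

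For general $t$, let $S$ be the set of endpoints of diluted edges. By (11), replacing $q_{H^t}(v)$ by $q_H(v)$ in (16) costs at most $\epsilon|S|\,\|G\|_2^2$ in the limit. Hence
$$\limsup|q_{H^t}(y)-\psi^\epsilon q_H(0)|\le K_t\epsilon,\qquad\psi^\epsilon:=\sum_v\varphi(v-y)G^t(y,v)\in[0,1].$$
Take $\psi_t(y)=\limsup_{\epsilon\to0}\psi^\epsilon$. ∎

## 6. Factorisation of the response

Call a critical sequence *admissible* if (P) holds along it with a fixed $K_0$. Call a sequence *subcritical* if $h=0$, $\beta\to\beta_c$ from below, and $\chi_\infty^2/V\to0$.

By (1), subcritical sequences are admissible and satisfy $\chi\sim\chi_\infty$. They also satisfy $\bar p\to1$, because (8) and (11) give $1-\bar p\le\chi^2/V$ at $h=0$.

**Proposition 7.** For every local dilution $t$ and $x,y\in\mathbb Z^d$ there is a constant $c_t(x,y)$ such that, along every admissible sequence,
$$p_{J^t}(x,y)-c_t(x,y)\,\bar p\to0 .$$

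*Proof.* Again assume $h>0$. Constants may depend on $t,x,y$. Put $R=\lfloor\sqrt L\rfloor$ and $C^{\rm out}=C\setminus B_R$. By (P), $\tau(u,w)\le K|u-w|^{2-d}$ for $u,w\in B_R$. So for each fixed $z$,
$$\sum_{w\in B_R}\tau(x,w)\tau(z,w)\le K|z|^{4-d}. \tag{17}$$
Write $\approx$ for equality up to $O(|z|^{4-d})+o(1)$.

*Step 1: one distant point.* We claim that
$$p_{J^t}(x,z)\approx\psi_t(x)\bar p. \tag{18}$$
In formula (9) for $p_{J^t}(x,z)$, replace $D$ by $D^{\rm out}$ inside $q^\circ$. By (4), (11) and (17), this costs $O(|z|^{4-d})$. Next replace $\mu_{J^t}^{z\star}$ by $\mu_J^{z\star}$, which costs $O(|z|^{2-d})$ by Lemma 3. Lemma 6 now gives
$$p_{J^t}(x,z)\approx\psi_t(x)\cdot\frac1m\sum_D\mu_J^{z\star}(D)\,q^\circ_{J\setminus D^{\rm out}}(0).$$
The second factor does not depend on $t$. Taking $t\equiv1$ and applying Proposition 5 shows that it is $\approx\bar p$. This proves (18).

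*Step 2: separating the near and far parts of the cluster.* With $C=\mathcal C(x)$, define
$$\Lambda_t[F]=\frac1\chi\sum_{a\in\mathbb T}\mathbf E_{J^t}^{xa,\emptyset}\big[F\,\mathbf 1[\star\notin C]\big],\qquad Q=q_{J\setminus C^{\rm out}}(0).$$
The measure $\Lambda_t$ has mass at most $1$, and $p_{J^t}(x,y)=\Lambda_t[q_{J^t\setminus C}(y)]$.

By Lemma 6, $Q=q_{J\setminus C^{\rm out}}(z)+o(1)$ uniformly in $C$. Then (8), (11) and (17) give $\Lambda_t[Q]\approx p_{J^t}(x,z)$. Using (18) and letting $|z|\to\infty$,
$$\Lambda_t[Q]=\psi_t(x)\bar p+o(1).$$

For a finite set $E$ of lattice edges, let $t'$ be $t$ set to zero on $E$. Then
$$\Lambda_t\big[Q\,\mathbf 1[n_1+n_2=0\text{ on }E]\big]=(Z_{J^{t'}}/Z_{J^t})^2\Lambda_{t'}[Q]=(\zeta_{t'}/\zeta_t)^2\psi_{t'}(x)\,\bar p+o(1).$$
These indicators form a basis of the local functions of the set of open edges. Define a linear functional $\ell$ on such functions by
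$$\ell\big(\mathbf 1[n_1+n_2=0\text{ on }E]\big)=(\zeta_{t'}/\zeta_t)^2\psi_{t'}(x). \tag{19}$$
It does not depend on the sequence, and for every such local function $F$,
$$\Lambda_t[QF]=\ell(F)\bar p+o(1). \tag{20}$$

*Step 3: removing the middle part.* Let $C_r$ be the set of sites connected to $x$ within $B_r$. For $w\in B_r$ we claim that $\Lambda_t[w\in C\setminus C_r]\le e_r(x,w)$. The event depends only on the currents inside $C$, so as in (7) its weight is largest at $h=0$. There the bound follows by switching $xw$ and applying (6).

Use this bound for $w\in B_{\sqrt r}$, and the bound $\tau(x,w)$ from (8) for the other $w\in B_R$. By (11) and (14),
$$0\le\Lambda_t\big[q_{J^t\setminus(C_r\cup C^{\rm out})}(y)-q_{J^t\setminus C}(y)\big]\le Kr^{4-d}+Kr^{(4-d)/2}+o(1).$$

Define a local function $F_r$ as follows. If $y\in C_r$, put $F_r=0$. Otherwise put $F_r=\psi_{t''}(y)$, where $t''$ is $t$ set to zero on the edges touching $C_r$. There are finitely many possible $C_r$, so Lemma 6 gives, uniformly,
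$$q_{J^t\setminus(C_r\cup C^{\rm out})}(y)=F_rQ+o(1).$$
By (20),
$$p_{J^t}(x,y)=\ell(F_r)\,\bar p+O(r^{-1/2})+o(1).$$
Applying this along one subcritical sequence, where $\bar p\to1$, shows that $\ell(F_r)$ is a Cauchy sequence. Its limit is the required $c_t(x,y)$. ∎

## 7. The constants A and g

Put $c=c_1(0,e_1)$. The first assertion below recovers the theorem of Panis [Pan], with the constant in the form we need.

**Proposition 8.** We have $c>0$ and $\chi_\infty(\beta)\sim A/(\beta_c-\beta)$, where $A=1/(2dc)$. Moreover, there is $g\in[0,\infty)$ such that $g_L(\beta)\to g$ along every subcritical sequence.

*Proof.* By (10) and symmetry,
$$\partial_\beta m=d\,\partial_h\tau(0,e_1)=2d\,m\chi\,p(0,e_1). \tag{21}$$
Dividing by $h$ and letting $h\to0$ gives $-\partial_\beta\chi^{-1}=2d\,p^\circ(0,e_1)$. By Proposition 7, this is arbitrarily close to $2dc$ once $\beta_c-\beta>0$ and $\chi_\infty^2/V$ are small enough. Integrate over $[\beta,\beta']$, let $L\to\infty$, and then let $\beta'\uparrow\beta_c$. This gives $\chi_\infty^{-1}=(2dc+o(1))(\beta_c-\beta)$, and $c>0$ by (I1).

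Now take a subcritical sequence and recall that $g_L=2\pi(k)$. By (5), $\pi(w\in C)\le2\tau(0,w)$. So (11) and (1) give
$$\pi\big(|k(C)-k(C\cap B_r)|\big)\le K\big(r^{4-d}+\chi_\infty^2/V\big).$$
For each fixed $S\subset B_r$ containing $0$, the number $k(S)$ converges, by Proposition 7 and bounded convergence. It remains to show that the law of $C\cap B_r$ under $\pi$ converges.

By (3), for finite $S$,
$$\pi(C\cap S=\emptyset)=\mathbf E_J^{\emptyset,\emptyset}\big[q^\circ_{J\setminus\mathcal C(S)}(0)^2\big].$$
By (4), the probability that $\mathcal C(S)$ reaches $\partial B_n$ is at most $\sum_{w\in S}\sum_{z\in\partial B_n}\tau(w,z)^2$. Its limit is $O(n^{3-d})$. For each finite $D$, the probability of the local event $\mathcal C(S)=D$ converges, and $q^\circ_{J\setminus D}(0)$ converges by Lemma 6. So $\pi(C\cap S=\emptyset)$ converges, and inclusion–exclusion gives the claim.

Thus $g_L$ converges. Interlacing two subcritical sequences shows that the limit does not depend on the sequence. ∎

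## 8. Proof of Theorem 1

Put $X=M/V^{3/4}$ and $\beta(s)=\beta_c+sV^{-1/2}$, and define
$$\mathcal Z_L(s,\eta)=\langle e^{\eta X}\rangle_{\beta(s),0},\qquad v_L(s)=\langle X^2\rangle_{\beta(s),0}=\chi V^{-1/2}.$$
The function $v_L$ is continuous and increasing. Since $m\le h\chi$,
$$\mathcal Z_L(s,\eta)\le e^{v_L(s)\eta^2/2}. \tag{22}$$
By (1) and Proposition 8, for each fixed $\lambda>0$,
$$v_L(-\lambda)=A/\lambda+O(\lambda^{-3})+o(1). \tag{23}$$

In Steps 1–3 we take a sequence of sizes $L\to\infty$ and numbers $s_L\to s_*$, and **assume that $v_L(s_L)$ is bounded**. Step 5 removes this assumption.

**Step 1: hypothesis (P).** At $s=-1$ and $h=0$, (P) follows from (1). For $-1\le s\le s_L$, the Lebowitz inequality and (I3) give
$$\partial_\beta\tau(0,x)\le\sum_u\sum_{v\sim u}\tau(0,u)\tau(v,x)\le2d\,(K+\chi^2/V)\le K.$$
By integration and monotonicity, (P) holds at zero field for all $s\le s_L$.

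By GHS, $\tau\le\tau^\circ+m^2\le\tau^\circ+h^2\chi^2$. So (P) also holds uniformly for $h=\eta V^{-3/4}$ with $\eta\ge0$ bounded.

**Step 2: temperature acts as a Curie–Weiss interaction.** With $h=\eta V^{-3/4}$, (10) gives
$$\frac{\partial_s\mathcal Z_L}{\mathcal Z_L}=dV^{1/2}(\tau-\tau^\circ)(0,e_1)=dV^{1/2}\int_0^h2m\chi\,p(0,e_1)\,dh',$$
$$\frac{\partial_\eta^2\mathcal Z_L}{\mathcal Z_L}-v_L(s)=V^{-1/2}\sum_x(\tau-\tau^\circ)(0,x)=V^{1/2}\int_0^h2m\chi\,\bar p\,dh' .$$
Here $V^{1/2}\int_0^h2m\chi\,dh'\le\eta^2v_L(s)^2$. Proposition 7 applies to every admissible sequence, and $dc=1/(2A)$. Therefore
$$\partial_s\mathcal Z_L=\frac1{2A}\big(\partial_\eta^2-v_L(s)\big)\mathcal Z_L+o(1), \tag{24}$$
uniformly for bounded $\eta$ and bounded $s\le s_L$.

By (22) and (24), the functions $\mathcal Z_L(\min(s,s_L),\eta)$ are locally bounded and equicontinuous. Pass to a subsequence along which they converge. For each $s\le s_*$, the law of $X$ at $\min(s,s_L)$ then converges, with all moments and exponential moments, to a law $\tilde\nu_s$. Let $\tilde v(s)$ be its variance. By equicontinuity, the law at $s_L$ converges to $\tilde\nu_{s_*}$.

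By (24) and uniqueness of Laplace transforms,
$$\tilde\nu_s-\tilde\nu_{s'}=\frac1{2A}\int_{s'}^s\big(x^2-\tilde v(r)\big)\tilde\nu_r\,dr$$
as signed measures. On each bounded interval of $x$ this is a linear equation with bounded coefficients, so its solution is unique. Hence there is a nonzero Radon measure $\omega$ such that
$$\tilde\nu_s(dx)\propto e^{sx^2/(2A)}\omega(dx)\qquad\text{for all }s\le s_*. \tag{25}$$

**Step 3: identification of $\omega$.** In this step $o(1)$ refers to $\lambda\to\infty$. At $s=-\lambda$ we have $\chi_\infty^2/V\to A^2/\lambda^2$. So Proposition 8 implies $\limsup_L|g_L(\beta(-\lambda))-g|=o(1)$.

Integrating Proposition 4 in $h$, and writing $\tilde v=\tilde v(-\lambda)$, gives
$$\log\int e^{\eta x}d\tilde\nu_{-\lambda}=\frac{\tilde v\eta^2}2-\frac{g+o(1)}{24}\tilde v^4\eta^4+O(\tilde v^7\eta^6).$$
Take $\eta=\lambda y/A$. By (23), the right side equals
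$$\frac{\lambda y^2}{2A}-\frac{gy^4}{24}+o(1),$$
locally uniformly in $y$.

Let $\omega_\lambda$ be the density of the convolution of $\omega$ with the centred Gaussian of variance $A/\lambda$. By (25) and completing the square, the left side equals $\lambda y^2/(2A)+\log(\omega_\lambda(y)/\omega_\lambda(0))$. Thus
$$\omega_\lambda(y)/\omega_\lambda(0)\to e^{-gy^4/24}\quad\text{locally uniformly.}$$

Since $\omega$ integrates a Gaussian, $\omega_\lambda(y)dy\to\omega$ vaguely. As $\omega\neq0$, we conclude that $\omega(dy)\propto e^{-gy^4/24}dy$. The limit does not depend on the subsequence, so the law of $X$ at $s_L$ converges to $\nu_{s_*}$, with all moments.

**Step 4: $g>0$.** By (23), Steps 1–3 apply with $s_L=-c_4$. If $g$ were $0$, the limit would be Gaussian, contradicting (I5). So $\nu_s$ is a probability measure for every real $s$, and $f$ is finite and increasing.

**Step 5: $v_L$ is bounded.** Fix $S>0$. Choose $K_1$ larger than both $f(S)$ and $\limsup_Lv_L(-1)$. Suppose that $v_L(S)>K_1$ for infinitely many $L$.

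By continuity there are then $s_L\in[-1,S]$ with $v_L(s_L)=K_1$. Along a subsequence, $s_L\to s_*$. Steps 1–3 give $K_1=f(s_*)\le f(S)$, a contradiction.

So the assumption of Steps 1–3 always holds. Together with (22) and Vitali's theorem, this proves (a).

**Step 6: part (b).** Fix $\lambda\ge c_4$. Since $\delta(x_L)\to0$, Proposition 5 shows that $\tau(0,x_L)-\chi/V$ changes by $o(V^{-1/2})$ between $\beta(-\lambda)$ and $\beta_L$.

At $\beta(-\lambda)$ this quantity equals $G_{\beta(-\lambda)}(x_L)+O(\lambda^{-1}V^{-1/2})$, by (1) and (I5). By the Lebowitz inequality and (I1),
$$0\le G(x_L)-G_{\beta(-\lambda)}(x_L)\le K\lambda V^{-1/2}|x_L|^{4-d}=o(V^{-1/2}).$$
Let $L\to\infty$, use $\chi\sim f(s)V^{1/2}$ at $\beta_L$, and then let $\lambda\to\infty$.

**Step 7: part (c).** The entire function $\int e^{zx}d\nu_s$ has the non-integer order $4/3$, so it has infinitely many zeros. Part (c) now follows from (a), the Lee–Yang theorem and Hurwitz's theorem. ∎

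## 9. Proof of Theorem 2

### 9.1 Lower bound

The following comparison is in the spirit of Ruozzi's inequality for partition functions of graph covers [R].

**Lemma 9.** For $h>0$ we have $m_L(\beta,h)\le m_\infty(\beta,h)$.

*Proof.* The torus of side $2L$ arises from $\mathbb T$ by $d$ successive double covers. By (I2), it suffices to show that passing to a double cover does not decrease the magnetisation.

A double cover consists of two copies of a graph, with spins $\sigma,\sigma'$, in which the edges of some set $E$ are crossed. Let $S=\{x:\sigma_x=\sigma'_x\}$. Given $S$, the variables $(\sigma+\sigma')/2$ on $S$ and $(\sigma-\sigma')/2$ on $S^c$ are independent Ising models. Their parameters are $(2\beta,2h)$ and $(2\beta,0)$, and in the second model the couplings on $E$ have reversed sign.

If $E=\emptyset$, the law of $S$ is proportional to $Z_S(2\beta,2h)Z_{S^c}(2\beta,0)$. By Griffiths' inequalities it satisfies the FKG lattice condition.

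Crossing $E$ multiplies this weight by the probability, under the free FK measure on $S^c$, that every open cycle contains an even number of edges of $E$. This factor is increasing in $S$. So is the conditional magnetisation $\langle\sigma_x\rangle_{S,2\beta,2h}$, taken to be $0$ when $x\notin S$. The FKG inequality concludes the proof. ∎

Fix $N>0$ and choose $L=L(\varepsilon)$ with $V\varepsilon^4\to N$. By Theorem 1(a), $\varepsilon^{-1}m_L(\beta_c+s\varepsilon^2,\eta\varepsilon^3)$ converges to the mean of the density proportional to
$$\exp\Big(N\Big[\eta x+\frac{sx^2}{2A}-\frac{gx^4}{24}\Big]\Big).$$
As $N\to\infty$, this mean tends to the unique maximiser of the exponent, which is the root in Theorem 2. Lemma 9 gives the lower bound.

### 9.2 Upper bound

We prove an asymptotically sharp version of the Burgers-type inequality used for extrapolation in [AF]. It does not require (P).

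**Lemma 10.** Along every critical sequence with $h>0$,
$$\partial_\beta m\le A^{-1}m\,\partial_hm+o(m^2/h).$$

*Proof.* By the Lee–Yang theorem, $m=V^{-1}\sum_j2h/(h^2+\alpha_j^2)$ with real $\alpha_j$. Termwise differentiation gives $|\partial_h^2m|\le6m/h^2$. By concavity, $0\le\partial_hm\le m/h$.

Let $t$ be a local dilution and fix a small $\epsilon>0$. By concavity, $\partial_h\langle\sigma_0\rangle_{J^t}$ lies between its difference quotients over $[(1-\epsilon)h,h]$ and $[h,(1+\epsilon)h]$. By Lemma 6, these equal $\psi_t(0)$ times the corresponding quotients of $m$, up to $o(m/h)$. The quotients of $m$ equal $\partial_hm+O(\epsilon m/h)$. Hence
$$\partial_h\langle\sigma_0\rangle_{J^t}=\psi_t(0)\,\partial_hm+o(m/h).$$

Use the notation of Proposition 7 for the undiluted model, with $x=0$ and $y=e_1$. If $t$ is zero on a finite edge set $E$ and one elsewhere, then
$$\chi\Lambda_1[n_1+n_2=0\text{ on }E]=(Z_{J^t}/Z_J)^2\,\partial_h\langle\sigma_0\rangle_{J^t}.$$
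By (19), it follows that $\chi\Lambda_1[F]=\ell(F)\partial_hm+o(m/h)$ for every local function $F$ of the open edges.

Griffiths' inequality and Lemma 6 give $q_{J\setminus C}(e_1)\le q_{J\setminus C_r}(e_1)=F_r+o(1)$. So (21) yields
$$\partial_\beta m\le2d\,\ell(F_r)\,m\,\partial_hm+o(m^2/h).$$
Finally, $2d\,\ell(F_r)\to2dc=A^{-1}$ as $r\to\infty$. ∎

Fix $s_0\in\mathbb R$ and $\eta_0>0$. Let $x_0$ be larger than the corresponding root, so that
$$\eta_0+s_0x_0/A-gx_0^3/6<0.$$
Choose $L=L(\varepsilon)$ so large that $V\varepsilon^4\to\infty$ and $|m_L-m_\infty|\le\varepsilon^2$ at $(\beta_c+s_0\varepsilon^2,\eta_0\varepsilon^3)$. For $s\in[-\lambda,s_0]$ put
$$\eta(s)=\eta_0+\frac{x_0(s_0-s)}A,\qquad\phi(s)=\varepsilon^{-1}m_L\big(\beta_c+s\varepsilon^2,\eta(s)\varepsilon^3\big)-x_0 .$$

The parameters $(L,\beta_c-\lambda\varepsilon^2,0)$ form a subcritical sequence. With $v=A/\lambda$ we have $v\,\eta(-\lambda)=x_0+v(\eta_0+s_0x_0/A)$. Propositions 4 and 8 therefore give
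$$\limsup_{\varepsilon\to0}\phi(-\lambda)\le v\big(\eta_0+s_0x_0/A-gx_0^3/6\big)+O(v^2).$$
Fix $\lambda$ so large that the right side is negative.

Wherever $\phi(s)\le0$, Lemma 10 gives
$$\phi'(s)\le A^{-1}\phi(s)\,\varepsilon^2\partial_hm+o(1)\le o(1),$$
uniformly in $s\in[-\lambda,s_0]$. So for small $\varepsilon$ the function $\phi$ never reaches $0$ on this interval. Hence $\limsup_{\varepsilon\to0}\varepsilon^{-1}m_\infty(\beta_c+s_0\varepsilon^2,\eta_0\varepsilon^3)\le x_0$. Letting $x_0$ decrease to the root completes the proof. ∎
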